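\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ob}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\q}{\mathbf q}
\newcommand{\p}{\mathbf p}
\newcommand{\f}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
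\newtheorem*{rem}{Remark}

\title[Generic sharpness of the fractal Weyl bound]{Generic sharpness of the fractal Weyl bound in obstacle scattering, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study scattering by three or more strictly convex obstacles satisfying Ikawa's condition, in any dimension. Nonnenmacher, Sj\"ostrand and Zworski proved that the number of resonances in the box $\{r\le\re\lambda\le r+1,\ \im\lambda\ge-\gamma\}$ is $O(r^{d_B+\eps})$, where $2d_B+1$ is the upper box dimension of the trapped set. We show that for generic smooth obstacles the exponent $d_B$ is attained in a strip of fixed depth. We assume neither a pinching of the Lyapunov exponents nor a bound on the dimension of the trapped set. The proof also shows that, generically, $d_B$ is the zero of the singular value pressure of the billiard map.
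\end{abstract}

\maketitle

\section{Introduction}

\subsection{A fractal lower bound}\

\para{Scattering by convex obstacles.}
Fix $d\ge1$ and $J\ge3$. We denote by $\mathfrak O$ the set of all configurations $\Ob=\Ob_1\cup\dots\cup\Ob_J\subset\R^{d+1}$ of compact convex bodies with smooth, positively curved boundaries which satisfy the \emph{Ikawa condition}: no obstacle meets the convex hull of two others. With the $C^\infty$ topology, $\mathfrak O$ is a Baire space.

The resonances of $\Ob$ are the poles of the meromorphic continuation, from $\im\lambda>0$, of the cut-off Dirichlet resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ of $\R^{d+1}\setminus\Ob$. Counting them with multiplicity, we set
\[
N(r,\gamma)=\#\{\text{resonances }\lambda:\ r\le\re\lambda\le r+1,\ \im\lambda\ge-\gamma\}.
\]

\para{Fractal Weyl bounds.}
The rays which never escape form a hyperbolic set for the billiard flow. We write its upper box dimension as $2d_B+1$. A cross-section of this set meets about $r^{d_B}$ Planck cells at frequency $r$, and one expects as many resonances. One inequality is known.

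\begin{thm}[Fractal Weyl upper bound, {\cite[Theorem 1]{NSZ}}]\label{thm:old}
For all $\Ob\in\mathfrak O$ and $\gamma,\eps>0$, one has $N(r,\gamma)=O(r^{d_B+\eps})$.
\end{thm}

The fractal Weyl conjecture asserts that the exponent is the right one when $\gamma$ is large (see \cite{LSZ} and \cite[Conjecture 5]{Zw}). Some restriction on $\gamma$ is needed: in the plane, Vacossin \cite{Va} lowered the exponent for every $\gamma$ smaller than half the classical decay rate. Our result is that, for generic obstacles, no such improvement is possible in deep strips.

\begin{thm}\label{thm:new}
Let $d\ge1$ and $J\ge3$. There is a residual subset of $\mathfrak O$ for each element of which there exists $\gamma_0$ such that
\[
\limsup_{r\to+\infty}\frac{\log N(r,\gamma)}{\log r}=d_B\qquad\text{for all }\gamma\ge\gamma_0 .
\]
On this subset, $d_B$ equals the number $D(\Ob)$ defined by \eqref{eq:D} below.
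\end{thm}

\begin{rem}
The theorem determines the exponent only. It gives $N(r,\gamma)=r^{d_B+o(1)}$ along a sequence, and not an asymptotic formula. It does not apply to any prescribed configuration, such as three discs. We have not tried to optimize $\gamma_0$, which can be chosen locally uniformly in $\Ob$.
\end{rem}

\para{More on obstacle scattering.}
The reduction of the problem to the boundary goes back to Ikawa \cite{Ik} and G\'erard \cite{Ge}. The conjecture is supported by computations for three discs \cite{LSZ} and for four balls in $\R^3$ \cite{EMW}. Rigorous lower bounds in strips come from trace formulas and are at most linear for the total number of resonances up to frequency $r$; see Petkov \cite{Pe}. They do not show that $N(r,\gamma)$ is unbounded. With the Dirichlet condition, even the existence of a strip with infinitely many resonances is delicate. It was proved for analytic obstacles by Chaubet and Petkov \cite{CP}.

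\para{Related results in open hyperbolic systems.}
\emph{Upper bounds.} Fractal bounds were introduced by Sj\"ostrand \cite{Sj90}. We refer to \cite{Zw,Va} for their history, and to \cite{Cu,So} for recent improvements in thin strips on hyperbolic surfaces.

\emph{Lower bounds.} The trace formula method meets the same linear barrier for hyperbolic surfaces \cite{GZ,JN}, for manifolds with hyperbolic trapping \cite{Sc} and for Axiom A flows \cite{JT}. The fractal exponent was obtained for a Walsh model of the open baker's map by Nonnenmacher and Zworski \cite{NZ}.

\emph{Generic and random perturbations.} Christiansen \cite{Ch} proved that generic potentials have a maximal order of growth of resonances in large discs. Hager \cite{Ha} and Sj\"ostrand \cite{Sj14} obtained Weyl laws under small random perturbations. The use of complex symmetry in \S\ref{sec:few} is borrowed from Sj\"ostrand's work.

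\emph{Dimension.} Formula \eqref{eq:D} is Falconer's \cite{Fa}. It is known to give the dimension of typical non-conformal attractors in several settings \cite{JPS,FS}, and Section \ref{sec:random} adapts the energy method of these papers.

\subsection{Statement of the main theorem}

Let $F$ be the billiard map on the coball bundle of $\partial\Ob$, and let $\T$ be its trapped set, of upper box dimension $2d_B$. The points of $\T$ are coded by their itineraries, which are all the sequences $(q_i)\in\{1,\dots,J\}^{\mathbb Z}$ with $q_i\ne q_{i+1}$. For a linear map $A$ with singular values $\alpha_1\ge\dots\ge\alpha_d$, and for $s=j+\theta\le d$ with $j\in\mathbb N$ and $0\le\theta<1$, put
\[
\phi^s(A)=\alpha_1\cdots\alpha_j\,\alpha_{j+1}^\theta=\|\wedge^jA\|^{1-\theta}\|\wedge^{j+1}A\|^\theta .
\]
We define $D=D(\Ob)$ by
\begin{equation}\label{eq:D}
P(D)=0,\qquad P(s)=\inf_n\frac1n\log\sum_{|\q|=n}\ \sup_{\rho\in[\q]}\phi^s\big(d_\rho F^n|_{E_s}\big).
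\end{equation}
Here $E_s$ is the stable bundle and $[\q]\subset\T$ is the cylinder of the word $\q$. The function $P$ is continuous and strictly decreasing, $P(0)>0$, and $P(d)<0$ by \cite{BR}. Thus $0<D<d$. Since $P(s)$ is an infimum of continuous functions of $\Ob$, the function $D$ is upper semicontinuous.

In \S\ref{sec:repeat} we define a dense set of configurations, said to be \emph{in general position}.

\begin{thm}\label{thm:main}
Every point of $\mathfrak O$ has a neighborhood $\mathcal V$, and there is $\gamma=\gamma(\mathcal V)$, with the following property. Let $\Ob\in\mathcal V$ be in general position, let $\mathcal U$ be a neighborhood of $\Ob$ and let $\eta>0$. For every large $r$, some configuration in $\mathcal U$ has more than $r^{D(\Ob)-\eta}$ resonances in
\[
\{|\re\lambda-r|\le2\log r,\ \im\lambda\ge-\gamma-1\}.
\]
\end{thm}

The essential point is that $\gamma$ does not depend on $\mathcal U$ or $\eta$.

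\subsubsection*{Sketch of the proof}
Put $h=1/r$ and suppose that all configurations in $\mathcal U$ have few resonances. After a typical tiny perturbation, the resolvent is bounded by some $h^{-K}$ away from its poles. The waves at time $T$ are then described by an operator of small rank, up to an error $h^{-K}e^{-\gamma T}$. The exponent $K$ depends on $\mathcal U$. To get a contradiction we must therefore find about $h^{-D}$ singular values larger than $e^{-CT}$ at a time $T$ which is an arbitrarily large multiple of the Ehrenfest time.

If $\T$ were thin, one could try to isolate a convenient family of rays by acting on the boundary. This fails when the reflection points fill open subsets of $\partial\Ob$. We use instead a descent in time, which never computes the propagator at long times.

Take a small spot of the boundary. Rays meeting the spot can be removed by an imaginary displacement, and the resulting operator is a linear combination of few operators with real displacements. The spot can also be tilted by an angle close to $h^{1/2}$, which translates the waves in phase space. We show that if the propagator has small rank at time $T$ for all tilts, then the propagator with the spot removed has small rank at time $T-c\log(1/h)$. After a bounded number of steps, each with a new spot, we reach a short time, at which the rank is visibly large.

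Each step takes place in boxes of size slightly larger than $h^{1/2}$, where the dynamics is linear. This is why no pinching is needed. The step rests on a fourth moment estimate for the Fourier transform between a stable and an unstable slice of $\T$, related to the additive energy of \cite{DZ}. That estimate requires that almost all Planck cells of a slice be evenly spread, and not only those which are typical for one invariant measure. We arrange this by a preliminary random perturbation.

\para{Plan of the paper.}
Sections \ref{sec:semi} and \ref{sec:dyn} contain semiclassical and dynamical preliminaries. Section \ref{sec:main} reduces Theorem \ref{thm:main} to Proposition \ref{prop:key}. The random perturbation is studied in Section \ref{sec:random}, and Proposition \ref{prop:key} is proved in Section \ref{sec:key}. Theorem \ref{thm:new} is deduced in Section \ref{sec:baire}.

\para{Notations.}
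Given a small $\eps>0$, we write
\[
\lambda=h^{-1}+z,\quad L=\log(1/h),\quad \ell=h^{1/2},\quad \Lambda=h^{-\eps},\quad b=e^{-L^{1/3}} .
\]
All statements are for $h$ small. We write $X\lap Y$ if $X\le h^{-C\eps}Y$ with $C$ independent of $\eps$ and $h$. A quantity is \emph{negligible} if it is $O(h^A)$, where $A$ can be made as large as we wish by taking the Taylor expansions below to a high enough fixed order. These orders are chosen last. We denote by $\mathcal N_t(X)$ the least number of balls of radius $t$ which cover $X$.

\section{Semiclassical preliminaries}\label{sec:semi}

\subsection{Approximate ranks}
Let $\rk_aS$ be the number of singular values of $S$ larger than $a$. We use freely that
\[
\rk_{a+a'}(S+S')\le\rk_aS+\rk_{a'}S',\qquad \rk_{a\|S_1\|\|S_2\|}(S_1SS_2)\le\rk_aS .
\]
If $S$ is defined on a space of dimension $k$, the Cauchy--Schwarz inequality gives, in terms of Schatten norms,
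\begin{equation}\label{eq:PZ}
\|S\|_2^2\ge2a^2k\ \Longrightarrow\ \rk_aS\ge a^4k^2\|S\|_4^{-4}.
\end{equation}

\begin{lem}\label{lem:cont}
Let $S(\beta)$ be holomorphic and polynomially bounded in $1/h$ on $\{|\beta|\le\Lambda^3+1,\ \im\beta\ge-1\}$. Then $S(i\Lambda)=\sum c_kS(\beta_k)+O(h^\infty)$, where $\beta_k\in[-\Lambda^3,\Lambda^3]$ and both the number of terms and $\sum|c_k|$ are $\lap1$.
\end{lem}

\begin{proof}
Apply Cauchy's formula on the upper half-disc of radius $\Lambda^3$ to $S(\beta)\exp(-\sqrt{1-i\beta/\Lambda})$. The half-circle contributes $O(h^\infty)$. Cut the diameter into intervals of length at most $1/10$, and replace $S$ on each of them by its Chebyshev interpolant of degree $\lfloor L^2\rfloor$.
\end{proof}

\subsection{Reduction to the boundary}
Let $H_j$ be the outgoing Poisson operator of the single obstacle $\Ob_j$. Define $\M=\M(z)$ on $L^2(\partial\Ob)$ by $\M_{jj}=0$ and $\M_{ij}v=-H_jv|_{\partial\Ob_i}$ for $i\neq j$, and put $G=(1-\M)^{-1}$. Nearby boundaries are parametrized as normal graphs $x\mapsto X(x)$ over a fixed one.

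We recall the following facts from \cite[\S6]{NSZ} and \cite[Appendix]{Ge}. They hold for $|\re z|\le3L$ and bounded $\im z$. Each estimate involves finitely many derivatives of the boundary, so they are uniform along families converging in $\mathfrak O$.

\begin{itemize}
\item[(B1)] The $H_j$ and the cut-off resolvents of the single obstacles are holomorphic and polynomially bounded. The same holds for each derivative of the smooth kernel of $\M$. The resonances are the zeros of $\det(1-\M)$, with multiplicity.
\item[(B2)] The semiclassical wavefront relation of $\M$ consists of straight segments from one obstacle to another. By the Ikawa condition, a segment which crosses or grazes the second obstacle has no successor.
\item[(B3)] When $(x',x)$ is near a pair of consecutive reflection points of a trapped ray, the kernel of $\M$ is
\begin{equation}\label{eq:kernel}
h^{-d/2}e^{i\lambda|X(x)-X(x')|}a(x,x';\lambda)+O(h^\infty).
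\end{equation}
The symbol $a$ is classical and elliptic, and its terms are smooth functions of finite jets of $X$ at $x$ and $x'$.
\end{itemize}

Let $M=M(z)$ be the open quantum map with kernel \eqref{eq:kernel}, cut off to a small fixed neighborhood of these pairs. It satisfies $\|M\|\le Ce^{-c\im z}$ for bounded $\im z\ge0$. We fix $y_0\ge1$ such that $\|M\|\le1/2$ for $\im z=y_0$.

Let $\chi_j\in C_c^\infty(\R^{d+1})$ have disjoint supports, with $\chi_j=1$ near $\Ob_j$. Let $\Sigma$ be a union of compact shells, away from $\Ob$, containing the supports of the $\nabla\chi_j$. We regard $\partial_\nu R$ as a function on $\partial\Ob\times\Sigma$.

\begin{lem}\label{lem:comp}
The quantities $1+\|G\|$, $1+\|\one_\Sigma R\one_\Sigma\|$, $1+\|\partial_\nu R\|_{C^0}$ and $1+\|\partial_\nu R\|_{C^1}$ are comparable up to factors $h^{-C}$. In particular $\|G\|\le h^{-C}$ for $\im z=y_0$.
\end{lem}

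\begin{proof}
Let $R_0$ be the free resolvent. The outgoing solution with boundary value $v$ is
\[
u=\sum_jH_j(Gv)_j=\sum_j\chi_jH_jv_j+R\sum_j[\Delta,\chi_j]H_jv_j .
\]
Outside the support of $\chi_j$ we have $H_j(Gv)_j=R_0[\Delta,\chi_j]u$. Since $Gv=v+\M Gv$, this bounds the first quantity by the second. Green's formula expresses $R-R_0$ through $\partial_\nu R$ and bounds the second by the third. Finally $R=R_0-\sum_jH_j(G\,R_0|_{\partial\Ob})_j$ and $G=1+\M G$ bound the fourth by the first.
\end{proof}

\begin{lem}\label{lem:model}
Let $P,\Pi$ be polynomially bounded operators such that the ranges of $P^*$ and $\Pi$ are microlocalized within $o(1)$ of $\T$. Then $PG\Pi=P(1-M)^{-1}\Pi+O(h^\infty)$ for $\im z=y_0$.
\end{lem}

\begin{proof}
The difference is $P(1-M)^{-1}(\M-M)G\Pi$. Expand both inverses to a large fixed order $n$. Every term contains one of the factors
\[
PM^i(\M-M),\qquad M^n(\M-M)\M^i\Pi,\qquad M^n(\M-M)\M^n\qquad(i<n).
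\]
They are $O(h^\infty)$ by (B2) and (B3), because a segment with a long past and a long future is close to a trapped one.
\end{proof}

The waves near time $T$ are described by the operators
\begin{equation}\label{eq:W}
\mathcal W_{T,l}=\int_{\im z=y_0,\ |\re z|\le L}z^le^{-z^2-iTz}\,G(z)\,dz,\qquad l\in\mathbb N .
\end{equation}

\section{Dynamical preliminaries}\label{sec:dyn}

\subsection{Hyperbolic dynamics}\label{sec:hyp}
We write $\rho=(\p,\f)\in\T$, with past $\p=(q_i)_{i<0}$ and future $\f=(q_i)_{i\ge0}$. The reflection points are denoted by $x_i$. The coding identifies the trapped sets of all configurations. The following facts are standard \cite{Ik,PS,KH}, with locally uniform constants.

There are wavefront functions $\psi_\p,\psi_\f$, defined near $x_0$ in $\R^{d+1}$, which depend only on the reflections at negative, respectively positive, times. The local unstable and stable manifolds of $\rho$ are the graphs of $\nabla\psi_\p$ and $-\nabla\psi_\f$, where $\nabla$ is the differential along the boundary. The point $x_0$ is a minimum of $(\psi_\p+\psi_\f)|_{\partial\Ob}$ with uniformly positive Hessian. The $d\psi$ are bounded in $C^\infty$. They change by $O(e^{-cn})$ in each $C^k$ if the first $n$ reflections, counted from time $0$, are unchanged.

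Let $V(\f)\subset\partial\Ob$ be a neighborhood of fixed small radius of
\[
X_\f=\{x_0(\p,\f):\p\text{ a past of }\f\}.
\]
If the word $\q=q_{-n}\dots q_{-1}$ can precede $\f$, each $y\in V(\q\f)$ is the point $x_{-n}$ of a unique ray with itinerary $\q\f$. We put $\Phi_\q(y)=x_0$. The maps $\Phi_\q$ are bounded in $C^\infty$, also as functions of smooth parameters of the boundary. The singular values of $d\Phi_\q$ lie between $e^{-Cn}$ and $Ce^{-cn}$. Two such rays whose itineraries last differ at time $-n$ satisfy
\begin{equation}\label{eq:sep}
e^{-Cn}\le|x_0-\tilde x_0|\le Ce^{-cn}.
\end{equation}
Similarly, near a trapped ray, the point of phase space at time $0$ is a function of $(x_{-n},x_{n'})$, bounded in $C^\infty$ uniformly in $n,n'\ge1$. At trapped rays, the singular values of its differential are comparable to those of $dF^n|_{E_s}$ along the past, together with those of $dF^{-n'}|_{E_u}$ along the future. Time reversal exchanges these two families.

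\subsection{Pressure and dimensions}\label{sec:press}
Fix $\Ob$, and put $s=D+\eps=j+\theta$ with $j=\lfloor D\rfloor$. Let $\bar a_i(\q)$ be the supremum of $\|\wedge^id\Phi_\q(y)\|$ over $y$, over $\f$ and over all configurations in a small neighborhood of $\Ob$. Set $\bar\phi=\bar a_j^{1-\theta}\bar a_{j+1}^{\theta}$. This function is submultiplicative up to a constant. If the neighborhood is small enough, then
\begin{equation}\label{eq:sum}
\sum_\q\bar\phi(\q)<\infty,\qquad \bar\phi(\q)\le Ce^{-c_3|\q|},
\end{equation}
with $c_3>0$ independent of $\eps$. The second bound holds because $D>0$. For the first, use $P(s)<0$ to choose $n$ for which the sum in \eqref{eq:D} is very small, and cut $\q$ into blocks of length $n$. Except for boundedly many blocks, the differential along a block is close to the differential along a trapped ray.

\begin{lem}\label{lem:maps}
Let $\Phi$ range over a $C^\infty$-bounded family of maps between balls of fixed size in Euclidean spaces.
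\begin{enumerate}
\item For $0<t<1$ and $B\ge1$, the image of $\{y:\|\wedge^id\Phi(y)\|\le Bt^i\text{ for all }i\}$ is covered by $C_\eps Bt^{-\eps}$ balls of radius $t$.
\item If the singular values of $d\Phi$ are at least $h^C$, then for $S\ge h$ and every $x$,
\[
\int\phi^s(d\Phi(y))\,\one_{|\Phi(y)-x|\le S}\,dy\lap S^s .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Yomdin's quantitative Sard theorem \cite{Yo} states that, for a $C^k$-bounded map on a ball of $\R^p$, the image of the set where the singular values are at most $\alpha_1\ge\alpha_2\ge\dots$ is covered by $C\sum_{i\ge0}\alpha_1\cdots\alpha_i\,t^{-i-(p-i)/k}$ balls of radius $t$. Take $k$ large and decompose dyadically the singular values exceeding $t$. This gives (1).

For (2), replace $\Phi$ on cubes of side $h^\eps$ by Taylor polynomials of bounded degree. By the area formula and B\'ezout's theorem, the integral over $\{|\Phi-x|\le2S\}$ of the modulus of an $i\times i$ minor is $O(S^i)$ on each cube. Use this for $i=j,j+1$ and apply H\"older's inequality.
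\end{proof}

\begin{lem}\label{lem:cover}
For all configurations converging to $\Ob$, eventually $\mathcal N_t(\T)\le C_\eps t^{-2D-3\eps}$ for $0<t<1$. In particular $d_B\le D$ on all of $\mathfrak O$.
\end{lem}

\begin{proof}
For each trapped ray, stop its past, and its reversed future, when $\alpha_{j+1}$ becomes comparable to $t$. This gives two words $\q,\q'$. At such a time $\prod_i\max(1,\alpha_i/t)$ is comparable to $t^{-s}\phi^s$. Apply Lemma \ref{lem:maps}(1) to the two-sided map of \S\ref{sec:hyp}, with $B=Ct^{-2s}\bar\phi(\q)\bar\phi(\q')$, and sum using \eqref{eq:sum}.
\end{proof}

We also need an invariant measure. By the subadditive variational principle \cite{CFH}, $P(D)=0$ is the supremum, over ergodic measures, of the entropy plus the growth rate of $\log\phi^D$. By \cite{ACW}, a hyperbolic ergodic measure is approximated by horseshoes with almost the same entropy, carrying a dominated splitting with the dimensions of the Oseledets splitting, on whose bundles the growth rates are uniformly close to the Lyapunov exponents. (The construction is local near the support of the measure.)

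Let $\mu$ be the measure of maximal entropy of such a horseshoe, which is a subshift of finite type. Let $\mu^-$ and $\mu^+$ be the laws of the past and of the future. Then $\mu\le C_\eps\,\mu^-\otimes\mu^+$, and we can arrange that
\begin{equation}\label{eq:mu}
\mu[\q]\le C_\eps e^{C\eps|\q|}\phi^s(d\Phi_\q(y_\q)),
\end{equation}
where $y_\q$ is the initial point of a ray of the horseshoe with itinerary $\q\f$. More generally, when $\mu[\q]>0$ and $\f$ is any admissible future, we take for $y_\q$ the initial point of a trapped ray which follows the horseshoe up to time $-1$. By domination, \eqref{eq:mu} persists for these rays and for nearby configurations. The same holds after time reversal, since $F$ is symplectic.

\subsection{Repeated reflection points}\label{sec:repeat}
Fix $n_0$ such that $\|d\Phi_\q\|\le1/4$ for $|\q|\ge n_0$. An equality $x_i=x_{i'}$ is a \emph{short repetition} if $0<|i-i'|<n_0$, and a \emph{long repetition} if $|i-i'|\ge n_0$. Contraction and \eqref{eq:sep} give the following.

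\begin{itemize}
\item[(R)] Fix the itinerary from time $i$ on, and $i'\ge i+n_0$. The condition $|x_i-x_{i'}|\le t$ confines $x_i$ to $O(1)$ balls of radius $Ct$. It therefore leaves $O(1)$ choices for the $c\log(1/t)$ letters before time $i$.
\end{itemize}

Let $\mathcal S\subset\T$ be the closed invariant set of rays all of whose reflections take part in a short repetition. We say that $\Ob$ is \emph{in general position} if $\mathcal S$ has zero topological entropy. The next argument follows the multijet method of \cite{PS}.

\begin{lem}\label{lem:gp}
Configurations in general position are dense in $\mathfrak O$.
\end{lem}

\begin{proof}
Consider a segment of a ray of $\mathcal S$, of large fixed length $n_1$, without long repetition. Choose $2d+1$ short repetitions $x_i=x_{i'}$ in it, more than $10n_0$ steps from each other and from the ends. For each of them $\{x_{i-1},x_{i+1}\}\ne\{x_{i'-1},x_{i'+1}\}$. Otherwise the ray would be periodic or would retrace itself, and the segment would have a long repetition.

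The equality of the two bisectors at $x_i$ is thus a nontrivial algebraic condition on the points. These $2d+1$ conditions involve disjoint sets of points. Let $p$ be the number of distinct points of the segment. The reflection law also prescribes the normal at $p-2$ of them at least. The $p$ points and their normals therefore lie in a semialgebraic set of codimension at least $(p-2)d+2d+1>pd$. By the multijet transversality theorem, a generic boundary has no such segment.

For such a boundary, each ray of $\mathcal S$ has a long repetition between the times $0$ and $n_1$. By (R), each future has boundedly many pasts in $\mathcal S$. So all invariant measures on $\mathcal S$ have zero entropy.
\end{proof}

From now on $\Ob$ is in general position. Given $n_2$ and $\delta_1$, call an index $i$ of a word \emph{clear} if all trapped rays with the same letters within distance $n_2$ of $i$ satisfy $|x_i-x_{i'}|>\delta_1$ for $0<|i-i'|<n_0$. The sequences without clear index form subshifts which decrease to $\mathcal S$ as $n_2\to\infty$ and $\delta_1\to0$. Their entropies therefore tend to $0$. Allowing a small proportion of exceptional indices increases the exponential growth rate only slightly. We can thus fix $n_2,\delta_1$ and $c_2>0$ so that
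\begin{equation}\label{eq:clear}
\#\{\q:|\q|=n,\ \q\text{ has fewer than }c_2n\text{ clear indices}\}\le Ce^{c_3n/4}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Reduction to a rank estimate}
The theorem follows from two opposite estimates on the operators \eqref{eq:W}.

\begin{prop}\label{prop:few}
Let $\mathcal U$ be a neighborhood of $\Ob$, and let $\gamma>0$. There is $K$ with the following property. Suppose that, along a sequence $h\to0$, every configuration in $\mathcal U$ has at most $k=k(h)$ resonances with $|\re z|\le2L$ and $\im z\ge-\gamma-1$. Then for any configurations $\Ob_h\to\Ob$, any fixed $l$ and $A$, and $0\le T\le AL$,
\[
\rk_a\mathcal W_{T,l}(\Ob_h)=O(k),\qquad a=h^{-K}e^{-\gamma T}.
\]
\end{prop}

\begin{prop}\label{prop:key}
There are locally uniform constants $c_*,C_*>0$ with the following property. Let $\Ob$ be in general position, $\eta>0$ and $m\ge1$. For small $h$ there are configurations $\Ob_h\to\Ob$, integers $l=O(1)$ and times $T=O(L)$ with $T\ge c_*mL$, such that
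\[
\rk_{h^{C_*m}}\mathcal W_{T,l}(\Ob_h)\ge h^{-D+\eta}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\gamma=(C_*+1)/c_*$. If the theorem fails along a sequence, Proposition \ref{prop:few} applies with $k=h^{-D+\eta}$. Apply Proposition \ref{prop:key} with $\eta/2$ and with $m>K$. Since $h^{-K}e^{-\gamma T}\le h^{C_*m}$, the two conclusions are incompatible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}\label{sec:few}\

\para{Step 1: a variation formula.}
Put $\mathfrak m=\|\partial_\nu R\|_{C^0}$ and $E_x=(R-R_0)(x,x)$ for $x\in\Sigma$. The kernel of $R$ is symmetric. Hadamard's formula, which extends analytically from $\im\lambda>0$, therefore shows that a normal velocity $f$ of the boundary produces the variation
\[
\dot E_x=\pm\int_{\partial\Ob}f\,\big(\partial_\nu R(\cdot,x)\big)^2 .
\]
Take nonnegative bumps $f_1,\dots,f_p$ of width $h^{C}$, centered on an $h^C$-net of $\partial\Ob$, with $C$ large. Displace the boundary of $\Ob_h$ by $\sum w_if_i$. We fix $K_1$ so large that, for $|w|_\infty\le h^{K_1}$, the real $w$ give configurations in $\mathcal U$, and $\M$ and the $H_j$ extend holomorphically to complex $w$ with polynomial bounds. The extension is obtained by pulling back to a fixed domain and using (B1) and a Neumann series.

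By Lemma \ref{lem:comp}, if $\mathfrak m\ge1$ then $\partial_\nu R$ is almost constant on an $h^C$-ball around its maximum. Hence, for real $w$,
\begin{equation}\label{eq:had}
\max_x|E_x|\le h^{-C}\mathfrak m,\qquad \max_{i,x}|\partial_{w_i}E_x|\ge h^{C}\mathfrak m^2,
\end{equation}
where $x$ runs over a net of $\Sigma$ of polynomial cardinality, and $C$ has been increased.

\para{Step 2: a polynomial bound for most $w$.}
Let $\mathcal D=\det(1-\M)$. The trace norm of $\M$ is polynomially bounded. So $\mathcal D$, $\mathcal DG$ and $\mathcal DE_x$ are holomorphic and bounded by $\exp(h^{-C})$. On $\im z=y_0$ we also have $|\mathcal D|^{-1}=|\det(1+\M G)|\le\exp(h^{-C})$. By the estimates of Jensen and Cartan, $\mathcal D$ has at most $h^{-C}$ zeros in the region considered, and $|\mathcal D|\ge\exp(-h^{-C'})$ at distance at least $h^{C+2}$ from the zeros. Call such points $z$ \emph{regular}.

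Fix $z$ and all coordinates of $w$ but one. Replace $\mathcal D$ and $\mathcal DE_x$ by Taylor polynomials in this coordinate, of degree $n=h^{-C''}$. Where $z$ is regular and $|w|_\infty\le h^{K_1+1}$, the function $E_x$ is then within $1$, in $C^1$, of a rational function $E$ of degree $n$. At distance $\delta$ from the zeros and poles of $E$ we have $|E'|\le2n\delta^{-1}|E|$.

Let $w$ be uniform in a real cube centered at $0$, of side between $h^{K_1+2}$ and $h^{K_1+1}$. Take for $\delta$ a high power of $h$, and use \eqref{eq:had} and Lemma \ref{lem:comp}. We find that for each $A_1$ there is $K$ such that, for each $z$,
\[
\mathbb P\big(z\text{ is regular and }\|G(z)\|>h^{-K}\big)\le h^{A_1}.
\]
By Fubini's theorem, with probability at least $1-h$ these exceptional $z$ have area at most $h^{A_1-2}$. On a disc of regular points, $\log\|G\|$ is subharmonic and at most $2h^{-C'}$. If $A_1$ is large, the mean value inequality gives $\|G\|\le3h^{-K}$ at \emph{all} points at distance at least $2h^{C+2}$ from the zeros.

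\para{Step 3: conclusion.}
For such $w$, push the contour in \eqref{eq:W} down to a line at depth between $\gamma$ and $\gamma+1$. Choose this line, and vertical sides with $L\le|\re z|\le2L$, at distance at least $2h^{C+2}$ from the zeros. The rank of each residue is at most the multiplicity of the resonance. Hence $\mathcal W_{T,l}(w)$ is within $h^{-K-1}e^{-\gamma T}$ of an operator of rank $k$.

It remains to return to $w=0$. The operator $\mathcal W_{T,l}(w)$ is holomorphic and polynomially bounded for $|w|_\infty\le h^{K_1}$. So for $|w|_\infty\le h^{K_1+2}$ and $q$ large but fixed,
\[
\sum_{i=0}^q(-1)^i\binom qi\mathcal W_{T,l}(iw)\quad\text{is negligible.}
\]
We can choose $w$ so that Step 2 applies to $w,2w,\dots,qw$. This proves the proposition with $K+2$ in place of $K$. \qed

\section{A random perturbation of the obstacles}\label{sec:random}

Choose a $b/2$-net of $\partial\Ob$ with $O(b^{-d})$ points, which we call \emph{spots}. Let $\chi\in C_c^\infty(B(0,2))$ be equal to $1$ on $B(0,1)$. Using an almost isometric chart near each spot $\sigma$, we displace the boundary in the normal direction by
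\[
e^{-\sqrt L}\sum_\sigma(\chi\,\omega_\sigma)\Big(\frac{x-\sigma}{b}\Big).
\]
The $\omega_\sigma$ are independent polynomials of degree at most $3$, with coefficients uniform in $[-1,1]$. These configurations converge to $\Ob$ in $\mathfrak O$, uniformly in $\omega$, and the reflection points move by $o(b)$.

We shall use twice the following remark. If a $C^2$-bounded map from a cube to $\R^p$ has $p$ singular values at least $\delta$ everywhere, then it pushes Lebesgue measure forward to a measure with density $O(\delta^{-C})$. To see this, cut the cube into cubes of side $c\delta$.

In this section $\eta\ge\eps$ is small, and the constants in exponents $C\eta$ depend only on $\Ob$. All words have length at most $C_0L$, where $C_0$ is large and depends only on $\Ob$.

\subsection{A two-point estimate}
Fix a future $\f$. For $y\in V(\q\f)$, consider the \emph{unperturbed} ray from $y$ with itinerary $\q\f$, up to time $L^2$. An index $i$ is \emph{free} if $x_i$ is at distance more than $40b$ from all the other reflection points. An index $i<0$ is \emph{recurrent} if $|x_i-x_{i'}|\le100b$ for some $i'\ge i+n_0$.

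Put $n_\eta=\lceil C_1\eta L\rceil$. We call $\q$ \emph{regular} if each subword of length $n_\eta$ has at least $c_2n_\eta$ clear indices, and if for every $y$ there are at most $c_2n_\eta/8$ recurrent indices.

\begin{lem}\label{lem:reg}
If $C_1$ is large, the sum of $\bar\phi(\q)$ over the irregular words is at most $h^{2\eta}$.
\end{lem}

\begin{proof}
For the first condition, use \eqref{eq:sum} and \eqref{eq:clear}. Suppose that the second fails, and put $n'=\lfloor c\log(1/b)\rfloor$. We can choose $k=\lfloor c_2n_\eta/(20n')\rfloor$ recurrent indices, more than $n'$ steps from each other and from the beginning of $\q$. There are at most $L^{4k}$ choices for these indices and their partners. Read the word from right to left. By (R), the $n'$ letters before each chosen index take $O(1)$ values. By \eqref{eq:sum}, the total weight is at most
\[
C_\eps\big(C_\eps L^4e^{-c_3n'}\big)^k\le e^{-c_2c_3n_\eta/40}.\qedhere
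\]
\end{proof}

\begin{lem}\label{lem:pair}
Let $\q=\mathbf a\mathbf c$ and $\tilde\q=\tilde{\mathbf a}\mathbf c$ be regular, where $\mathbf a$ and $\tilde{\mathbf a}$ end with different letters. For all $y,\tilde y$ and $h\le S\le h^{1/4}$,
\[
\E\Big[\phi^s(d\Phi_\q(y))\,\one_{|\Phi_\q(y)-\Phi_{\tilde\q}(\tilde y)|\le S}\Big]\le h^{-C\eta}\,\bar\phi(\mathbf a)\,S^s .
\]
\end{lem}

\begin{proof}
If $|\mathbf c|\le3n_\eta$, the event is empty by \eqref{eq:sep}. Otherwise, consider the clear indices in the second block of $n_\eta$ letters of $\mathbf c$. If such an index is not free for the first ray, it is recurrent, or its point is within $40b$ of the point of an earlier recurrent index. Among the clear indices attached in this way to one earlier index, all but the last are recurrent. So at most $c_2n_\eta/4$ of them fail to be free, and the same holds for the second ray. Some index $i$ of the block is therefore free for both rays.

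By \eqref{eq:sep}, $h^{C\eta}\le|x_i-\tilde x_i|\ll b$. Let $\sigma$ be a spot within $b/2$ of $x_i$, and condition on all the polynomials but $\omega_\sigma$. The point $x_i$ is a nondegenerate minimum, on the boundary, of the sum of an incoming and an outgoing wavefront function. These functions depend on $\omega_\sigma$ only through reflections after time $L^2$, hence negligibly. A variation of the boundary which vanishes at $x_i$ thus moves $x_i$, and then $x_{i+1}$, by a uniformly invertible linear function of its gradient at $x_i$.

Cubic polynomials have arbitrary $1$-jets at two points. It follows that $\omega_\sigma\mapsto(x_{i+1},\tilde x_{i+1})$ has $2d$ singular values at least $h^{C\eta}$. So this pair has a density bounded by $h^{-C\eta}$.

Let $\mathbf c'$ be the part of $\mathbf c$ after the index $i$. The map $\Phi_{\mathbf c'}$ depends negligibly on $\omega_\sigma$, and
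\[
\phi^s(d\Phi_\q(y))\le C\bar\phi(\mathbf a)\,\phi^s(d\Phi_{\mathbf c'}(x_{i+1})).
\]
We conclude by Lemma \ref{lem:maps}(2) for $\Phi_{\mathbf c'}$.
\end{proof}

\subsection{Non-concentration on slices}

\begin{lem}\label{lem:frost}
Outside a set of $(\omega,\rho)$ of $\mathbb P\otimes\mu$-measure $O(h^\eps)$, the point $\rho=(\p,\f)$ satisfies, for $h\le S\le h^{1/3}$,
\begin{equation}\label{eq:G1}
\mu^-\{\p':(\p',\f)\in B(\rho,S)\}\lap S^D,\qquad\mu^+\{\f':(\p,\f')\in B(\rho,S)\}\lap S^D .
\end{equation}
\end{lem}

\begin{proof}
Fix $\f$, take $\eta=C\eps$, and consider words of length $\lfloor C_0L\rfloor$. They determine $x_0$ up to $h^2$, and each has mass at most $h^d$. By \eqref{eq:mu} and Lemma \ref{lem:reg}, the irregular ones have total mass at most $h^{2\eps}$. By \eqref{eq:mu}, \eqref{eq:sum} and Lemma \ref{lem:pair},
\[
\E\sum_{\q,\tilde\q\text{ regular}}\mu[\q]\mu[\tilde\q]\,\one_{|\Phi_\q(y_\q)-\Phi_{\tilde\q}(y_{\tilde\q})|\le S}\lap S^s .
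\]
Markov's inequality, for dyadic $S$, gives the first bound for the regular part of $\mu^-$. By the Besicovitch covering theorem, the centers of balls in which the irregular part dominates have mass $O(h^{2\eps})$. Integrate in $\f$, using $\mu\le C_\eps\mu^-\otimes\mu^+$. The second bound follows by time reversal.
\end{proof}

The next lemma concerns the whole slice $X_\f$, and not only its $\mu$-typical part.

\begin{lem}\label{lem:slice}
For each $\f$ there is a random partition $X_\f=X'\cup X''$ such that
\[
\E\,\mathcal N_\ell(X'')\lap h^{\eta}\ell^{-D},\qquad\mathcal N_\ell(X'\cap B(x,S))\le h^{-C\eta}(S/\ell)^D
\]
for all $x$ and $\ell\le S\le h^{1/3}$.
\end{lem}

\begin{proof}
Consider the finite measure
\[
\mathfrak n=\sum_{\q\text{ regular}}(\Phi_\q)_*\big(\phi^s(d\Phi_\q(y))\,dy\big).
\]
Use Lemma \ref{lem:pair}, or Lemma \ref{lem:maps}(2) when one word is a final segment of the other. With \eqref{eq:sum} this gives
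\begin{equation}\label{eq:energy}
\E\ \mathfrak n\otimes\mathfrak n\{|x-x'|\le S\}\le h^{-C\eta}S^s,\qquad h\le S\le h^{1/4}.
\end{equation}
We claim that all $x\in X_\f$, outside a set with $\mathcal N_\ell\lap h^{2\eta}\ell^{-D}$, satisfy
\begin{equation}\label{eq:dom}
\mathfrak n(B(x,\ell))\ge h^{C\eta}\ell^s .
\end{equation}
Assume this. Let $X'$ consist of the points which satisfy \eqref{eq:dom} and also $\mathfrak n(B(x,4S))\le h^{-C'\eta}S^s$ for all dyadic $S$ in the range. The bound on $X'$ follows by packing balls of radius $\ell$. For $C'$ large, the bound on $X''$ follows in the same way from \eqref{eq:energy} and Markov's inequality.

\smallskip\emph{Choice of a word.}
Put $\delta=h^{C_2\eta}$. Let $\q$ be a final segment of the past of $x$, write $x=\Phi_\q(y_0)$, and set
\[
\hat a_i=\sup_{B(y_0,\delta)}\|\wedge^id\Phi_\q\|,\qquad\hat\phi=\hat a_j^{1-\theta}\hat a_{j+1}^\theta .
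\]
On balls of radius $O(\delta)$, the map $\Phi_\q$ is negligibly close to a polynomial of bounded degree. For such polynomials, suprema over concentric balls of comparable radii are comparable, and the supremum of a product is comparable to the product of the suprema. So $\hat a_i$ changes by a bounded factor when a letter is added to $\q$, and $\hat a_{i-1}\hat a_{i+1}=O(\hat a_i^2)$. We can therefore choose $\q$ with $\hat a_{j+1}\asymp\ell\hat a_j$. Then
\begin{equation}\label{eq:hat}
\hat a_i\ell^{-i}=O(\hat a_j\ell^{-j})\ \text{ for all }i,\qquad\hat a_j\ell^{-j}\asymp\hat\phi\,\ell^{-s}.
\end{equation}
Discard $x$ if $\q$ is irregular or if $\hat\phi\le h^{2\eta}\bar\phi(\q)$. By Lemma \ref{lem:maps}(1), Lemma \ref{lem:reg} and \eqref{eq:sum}, the discarded set has $\mathcal N_\ell\lap h^{2\eta}\ell^{-D}$.

\smallskip\emph{Proof of \eqref{eq:dom}.}
For the remaining points, $\hat a_j\ge h^{2\eta/(1-\theta)}\bar a_j(\q)$. By interpolation with high derivatives, the gradients of the $j\times j$ minors are $O(h^{-\eps}\bar a_j(\q))$. If $C_2$ is large, one minor is therefore comparable to $\hat a_j$ on all of $B(y_0,\delta)$. If $D$ is not an integer, the same argument applies to $j+1$. If $D$ is an integer, then $\theta=\eps$. In both cases $\phi^s(d\Phi_\q)\gap\hat\phi$ on the ball.

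Write $\Phi_\q=(\Phi',\Phi'')$ and $y=(y',y'')$, so that the chosen minor is $\det\partial_{y'}\Phi'$. By Cramer's rule and \eqref{eq:hat}, the differential of $y\mapsto(\Phi'/\ell,y'')$ has a bounded inverse. So this map has an inverse branch through $y_0$ on a ball of radius $c\delta$, whose image has volume at least $c\delta^d\ell^j/\hat a_j$.

In the new coordinates, each derivative of $\Phi''$ is either $\ell$ times a quotient of $j\times j$ minors, or a quotient of a $(j+1)\times(j+1)$ minor by the chosen one. It is thus $O(\ell)$, and the image of the branch is mapped into $B(x,\ell)$. Hence $\mathfrak n(B(x,\ell))\gap\hat\phi\,\delta^d\ell^j/\hat a_j\asymp\delta^d\ell^s$.
\end{proof}

\subsection{Local models}\label{sec:local}
Put $\Gamma=h^{-c_1}$, where $c_1>0$ is small and locally uniform. Call $\rho=(\p,\f)\in\T$ \emph{free} if its unperturbed ray satisfies $|x_0-x_i|>40b$ for $0<|i|\le L^2$. To such a point we attach a spot $\sigma$ within $b/2$ of the unperturbed $x_0$.

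Let $H=\nabla^2(\psi_\p+\psi_\f)(x_0)$, in the chart of $\sigma$. Near $\rho$ we use the affine coordinates
\begin{equation}\label{eq:uv}
v=\ell^{-1}\big(\delta\xi-\nabla^2\psi_\p\,\delta x\big),\qquad u=\ell^{-1}\delta x+H^{-1}v .
\end{equation}
They are symplectic up to the factor $h$. The unstable space is $\{v=0\}$ and the stable space is $\{u=0\}$. The wavefronts depend H\"older continuously on the point of $\T$. So, for $c_1$ small, a point $(\p',\f')$ within $O(\Gamma\ell)$ of $\rho$ has coordinates $(-H^{-1}v(\f'),v(\p'))+O(\Gamma^{-2})$, where
\[
v(\p')=\ell^{-1}\nabla(\psi_{\p'}-\psi_\p)(x_0),\qquad v(\f')=\ell^{-1}\nabla(\psi_{\f'}-\psi_\f)(x_0).
\]

We say that $\p'$ \emph{avoids the spot} if it shares its last $\sqrt L$ letters with $\p$, and the unperturbed ray $(\p',\f)$ misses $B(\sigma,3b)$ at the times $-L^2/2\le i<0$. Futures avoiding the spot are defined symmetrically. For these we compute the wavefronts with $\omega_\sigma$ replaced by $0$, which is a negligible change. We now define a set and a measure.

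Given a constant $C_3$, let $Y$ be the union of the unit lattice cubes within distance $\Lambda^{C_3}$ of
\[
\{v(\p'):\p'\text{ avoids the spot},\ |v(\p')|\le4\Gamma\}.
\]
Let $Y^*$ be the union of the cubes of $Y$ whose centers $v$ satisfy $|Y\cap B(v,t)|\le h^{-C_4\eta}t^D$ for all $t\ge1$. Put $w=\one_{Y^*}*g^2$, where $g(u)=\pi^{-d/4}e^{-|u|^2/2}$.

Next, restrict $\ell^{-D}\mu^+$ to the futures which avoid the spot and satisfy $|v(\f')|\le C\Gamma$, and push it forward by $\f'\mapsto v(\f')$. Keep only the points at which the balls of radius $t\ge\Gamma^{-3/2}$ have mass at most $\Lambda^{C}t^D$. This gives a measure $\nu^0$, and we put $\nu=(-H^{-1})_*\nu^0$. The constant in $\Lambda^C$ is so large that $\f'$ is kept whenever some $(\p',\f')$ within $O(\Gamma\ell)$ of $\rho$ satisfies \eqref{eq:G1}.

\begin{lem}\label{lem:fourth}
Let $C_4$ be large, depending only on $\Ob$, and let $\eps$ be small compared with $\eta/C_3$. Outside a set of $(\omega,\rho)$ of measure $O(h^\eps)$, if $\rho$ is free then
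\begin{equation}\label{eq:G2}
|Y\setminus Y^*|\lap h^\eta\Gamma^D,\qquad\iint w(v)w(v')\,|\hat\nu(v-v')|^2\,dv\,dv'\le h^{-C\eta}\Gamma^{2D}.
\end{equation}
\end{lem}

\begin{proof}
Integrate $\mathcal N_\ell(X''\cap B(x_0,C\Gamma\ell))$ over the $(\omega,\rho)$ satisfying \eqref{eq:G1}. By Lemma \ref{lem:slice} and Fubini's theorem, the result is $\lap h^\eta\Gamma^D$. Outside an exceptional set, the part $Y''$ of $Y$ which comes from $X''$ thus has volume $\lap h^\eta\Gamma^D$. The rest of $Y$ has volume at most $h^{-C\eta}t^D$ in balls of radius $t$. For $C_4>C$, each cube of $Y\setminus Y^*$ is therefore the center of a ball in which $Y''$ makes up half of $Y$. The Besicovitch covering theorem gives the first bound.

For the second, fix $\rho$ and all the polynomials but $\omega_\sigma$. The reflection point $X(x_0)\in\R^{d+1}$ determines the tangent plane at this point, by the reflection law. It therefore determines $w$ and $\nu^0$. The map $\omega_\sigma\mapsto(X(x_0),H)$ is a submersion with singular values at least $h^{o(1)}$. Indeed, the $1$-jet of the variation at $x_0$ moves $X(x_0)$ in all directions, and a variation with vanishing $1$-jet changes $H$ by a nonzero multiple of its Hessian.

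Up to a factor $h^{-o(1)}$, we may thus fix $w$ and $\nu^0$ and integrate $H$ over a compact set of positive matrices. For unit vectors $e$, the map $H\mapsto H^{-1}e$ is a submersion. So, for $0<|\zeta|\le C\Gamma$,
\[
\int|\hat\nu(\zeta)|^2dH\le\frac{C}{|\zeta|^{d}}\int_{|\zeta'|\le C|\zeta|}|\hat\nu^0(\zeta')|^2d\zeta'\le C\iint e^{-|\zeta|^2|u-u'|^2}d\nu^0(u)\,d\nu^0(u')\lap\frac{\Gamma^D}{|\zeta|^{D}}.
\]
Now $w\le1$, $D<d$, and $w$ has mass $O(h^{-C_4\eta}t^D)$ in balls of radius $t\ge1$. Hence $\iint w(v)w(v')|v-v'|^{-D}\lap h^{-2C_4\eta}\Gamma^D$. Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{Numerology and choice of the spots}
We may assume that $\eta$ is small. We fix $c_0>0$, locally uniform, such that $\|dF^n\|\le\Gamma^{1/2}$ for $n\le2c_0L$. We put
\[
\eta_j=C_5^{\,j-m}\eta/2,\qquad R_j=\Lambda^{j+2}\qquad(0\le j\le m),
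\]
where $C_5$ is large and depends only on $\Ob$. Finally $\eps$ is small compared with $\eta_0$. From now on the constants implicit in $\lap$ may depend on $m$. We take $C_3=m+4$.

By (R), the $\mu$-probability that $|x_i-x_{i'}|\le40b$ for some $|i|,|i'|\le2L^2$ with $|i-i'|\ge n_0$ tends to $0$. Combine this with \eqref{eq:clear} and Lemmas \ref{lem:frost} and \ref{lem:fourth}. We can then fix $\omega$, and a set $Z_m\subset\T$ with $\mu(Z_m)\ge1/2$, such that for $\rho\in Z_m$ and $|i|\le L^2$:
\begin{itemize}
\item $F^i\rho$ satisfies \eqref{eq:G1};
\item if $F^i\rho$ is free, it satisfies \eqref{eq:G2} for each of the parameters $2\eta_0,\dots,2\eta_{m-1}$;
\item among any $\eps L$ consecutive such points, at least one is free.
\end{itemize}
Henceforth $F$ and $\T$ refer to this perturbed configuration.

We construct sets $Z_j$ with $\mu(Z_j)\gap1$ by descending induction. Given $Z_{j+1}$, the pigeonhole principle provides an integer $n_j\in[c_0L,2c_0L]$, a spot $\sigma_j$, a number $\tau_j$ and a set $Z_j'\subset F^{-n_j}Z_{j+1}$ with $\mu(Z'_j)\gap1$, with the following properties. Each $\rho\in Z_j'$ is free with spot $\sigma_j$, and the ray from $F^{-1}\rho$ to $F^{n_j-1}\rho$ has length $\tau_j+O(h^\eps)$.

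By Lemma \ref{lem:cover}, $\T$ is covered by $\lap h^{-D}$ balls of radius $\ell/2$. So there is $Z_j\subset Z_j'$, of at least half the measure, with
\begin{equation}\label{eq:dense}
\mu(Z_j'\cap B(\rho,\ell))\gap h^D\qquad\text{for all }\rho\in Z_j .
\end{equation}

In the same way we find $n_{-1}\in[\eps L,3\eps L]$, a number $T_0$, and a subset of $F^{-n_{-1}-1}Z_0$ of measure $\gap1$. Its points are free with a common spot, and their first $n_{-1}$ segments have total length within $1$ of $T_0$. By \eqref{eq:G1} and the local product structure, balls of radius $S$ centered in this subset have measure $\lap S^{2D}$. It therefore contains a $\Lambda^{C}\ell$-separated set $Z_{-1}$, with $C$ large, such that
\begin{equation}\label{eq:card}
\#Z_{-1}\gap h^{-D}.
\end{equation}
Put $T_{j+1}=T_j+\tau_j$. Then $T_m=O(L)$ and $T_m\ge c_*mL$, with $c_*$ locally uniform.

Since the points are free, a ray through $Z_j'$ or $Z_{-1}$ comes within $30b$ of a later spot $\sigma_i$ only at the prescribed time, among the times $O(L)$. In particular the spots are more than $30b$ apart.

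Let $\varphi_\rho$ be the coherent state at $\rho$, in fixed charts. Let $\Pi$ map the basis vector of $\mathbb C^{Z_{-1}}$ indexed by $\rho$ to $\varphi_\rho$. Let $P_j$ be the FBI transform followed by restriction to the $R_j\ell$-neighborhood of $F^{-1}Z_j$. These operators are uniformly bounded.

\subsection{Tilting and damping the spots}
Let $\tilde\chi\in C_c^\infty(B(0,5),[0,1])$ be equal to $1$ on $B(0,4)$. We add to the boundary the outward displacement
\[
\sum_{j<m}\Big(\ell\,\langle t_j,x-\sigma_j\rangle\,\chi\big(\tfrac{x-\sigma_j}b\big)-h\beta_j\,\tilde\chi\big(\tfrac{x-\sigma_j}b\big)\Big),\qquad|t_j|\le R_{j+1}L^{-2},\quad|\beta_j|\le\Lambda^3+1 .
\]
These configurations still converge to $\Ob$. Expand \eqref{eq:kernel} in the variables $h\beta_j$. Up to a negligible error, the dependence on $\beta$ is through a factor $\exp(i\sum\beta_jp_j(x,x'))$ and a polynomial equal to $1+O(h^{1/2})$. Here $p_j\ge0$, and $p_j\ge c$ if $x$ or $x'$ lies in $B(\sigma_j,4b)$.

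We use this expression to define $M$ for $\im\beta_j\ge-1$. It is a Fourier integral operator with amplitude in the class $S_{C\eps}$, and it is holomorphic in $\beta$. We may assume that $y_0$ was chosen so large that $\|M\|\le1/2$ for $\im z=y_0$ in this range too. Let $W_{T,l}$ be defined by \eqref{eq:W} with $(1-M)^{-1}\Pi$ in place of $G$. For $T=O(L)$ it is polynomially bounded.

We call the spot $\sigma_j$ \emph{damped} if $\beta_j=i\Lambda$. The kernel of $M$ is then $O(h^\infty)$ over $B(\sigma_j,4b)$. In particular, $W_{T,l}$ then depends negligibly on $t_j$.

With a constant $C_6$ depending only on $d$, put $a_j=h^{1+C_6j}$, and consider the following statement.

\begin{itemize}
\item[$(S_j)$] Suppose that $\sigma_i$ is damped for $i\ge j$, and that $\beta_i\in[-\Lambda^3,\Lambda^3]$ for $i<j$. Then, for all tilts and each fixed $l$,
\[
\rk_{a_j}(P_jW_{T_j,l})\le h^{-D+\eta_j}.
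\]
\end{itemize}

Suppose that Proposition \ref{prop:key} fails, with $C_*=C_6+2$, along a sequence $h\to0$. By Lemma \ref{lem:model}, $P_mW_{T_m,l}$ is then within $O(ha_m)$ of an operator of rank $h^{-D+\eta}$, for all real parameters. Applying Lemma \ref{lem:cont} in each variable $\beta_j$ gives $(S_m)$. We will show that $(S_{j+1})$ implies $(S_j)$, and that $(S_0)$ fails for $l=0$. Only boundedly many values of $l$ are used.

\subsection{Propagation of coherent states}\label{sec:coh}
Fix $j<m$ and write $n=n_j$. By Lemma \ref{lem:cover}, we can choose $\lap(\Gamma\ell)^{-2D}$ \emph{centers} $\rho\in Z_j$ such that the boxes $\{|u|,|v|\le\Gamma\}$, in the coordinates \eqref{eq:uv}, cover $Z_j$.

Fix a center. Transport its coordinates to $F^{-1}\rho$ by the differential of $F$. Let $U$ be the corresponding composition of a chart, a phase space translation, a rescaling and a metaplectic operator. It takes values in $L^2(\R^d_u)$, where the Planck constant is $1$. At $F^{n-1}\rho$ choose similar coordinates, adapted to the unstable and stable spaces. The differential of $F^n$ becomes
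\[
(u,v)\mapsto(Au,A^{-T}v),\qquad\|A\|\le C\Gamma^{1/2},\quad\|A^{-1}\|\le1/2 .
\]
The linearized dynamics maps the squeezed state
\[
\varphi^A_{u,v'}(x)=|\det A|^{1/2}\,g(A(x-u))\,e^{i\langle v',Ax\rangle}
\]
to the standard coherent state at $(Au,v')$.

\begin{lem}\label{lem:coh}
Suppose that $\beta_i$ is real for $i\le j$. There is a translation $\mathsf T_t$ of $L^2(\R^d)$ by a vector $Bt_j+t'$, independent of $\beta$, with $\|B^{\pm1}\|\le C$ and with $|t'|\le R_j$ independent of $t_j$, for which the following holds. For $|u|,|v'|\le3\Gamma$ there is a linear functional $e(z)$ on $L^2(\partial\Ob)$ such that, for $\im z=y_0$ and $|\re z|\le L$,
\begin{equation}\label{eq:coh}
\langle\mathsf T_tU\,\cdot\,,\varphi^A_{u,v'}\rangle=e^{-i\tau_jz}\,e(z)M(z)^n+\text{negligible}.
\end{equation}
The functional $e(z)$ is a polynomial in $z$ of bounded degree. Its coefficients have norm at most $h^{-1}$, and they are microlocalized within $O(R_{j+1}L^{-1})$ of the point with coordinates $(Au,v')$.

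For $0\le i<n$, the functional $e(z)M(z)^i$ is, up to a negligible error, a polynomial in $z$ times $e^{i\tau z}$ for some $\tau\le\tau_j+1$.
\end{lem}

\begin{proof}
This is the usual propagation of wave packets for a small logarithmic time (see \cite[Chapter 4]{CR}, and \cite[\S2.4]{Va} for one step of an open map). The segment of ray considered stays away from the spots $\sigma_i$ with $i>j$. We expand each kernel along it, in the rescaled variables.

The quadratic part of the phase gives the metaplectic operator of $dF$. The $\beta_i$ give constant phases. A tilt $t_i$ gives a constant phase and a phase space translation of size $O(|t_i|)$. We move the unstable component of each translation to the initial time, and its stable component to the final time. Both are contracted in the process.

The spot $\sigma_j$ is met once, at $\rho$. There the tilt changes $\xi$ by a multiple of $\ell t_j$, with a factor bounded above and below, up to an error $O(b\ell|t_j|)$. By \eqref{eq:uv}, the unstable component is $Bt_j$ with $B$ close to a multiple of $H^{-1}$. The other tilts contribute $t'$. The stable components only shift the final point.

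All other terms of the expansion are polynomials in $z$ and in the rescaled variables, with a factor $\ell$ at least. The states involved have centers and widths at most $\Gamma^C$. If $c_1$ is small, each order of the expansion therefore gains $h^{1/4}$.

It follows that the transpose of $M^n$ maps a polynomial times the final Gaussian to a polynomial times the translated squeezed state, up to a negligible error. On polynomials, it acts as $e^{i\tau z}$ times a constant of modulus at least $e^{-Cn}$ times $1+O(h^{1/4})$, where $\tau$ is the length of the segment. We invert this action by a finite Neumann series. Since $\tau-\tau_j=O(h^\eps)$, we may also replace $e^{-i(\tau-\tau_j)z}$ by a Taylor polynomial. This gives \eqref{eq:coh}. The same expansion for $i<n$ steps gives the last assertion.
\end{proof}

Let $\F:L^2(\R^d)\to L^2(\R^{2d})$ be the isometric FBI transform with window $g$. Let $Y,Y^*,w,\nu$ be attached to the center as in \S\ref{sec:local}, with parameter $2\eta_j$.

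\begin{lem}\label{lem:out}
If $\sigma_j$ is damped, then $\F UW_{T_j,l}$ is negligible on $\{|u|,|v|\le3\Gamma,\ v\notin Y\}$.
\end{lem}

\begin{proof}
Up to a negligible error, $(1-M)^{-1}\Pi$ is a sum of $O(L)$ terms $M^i\Pi$. At each step we can insert a cut-off, at scale $\Lambda\ell$, to a neighborhood of the image of the preceding one. So these terms are microlocalized at endpoints of pseudo-orbits of $F$ which start in $Z_{-1}$, have jumps $O(R_m\ell)$, stay near $\T$, and miss $B(\sigma_j,7b/2)$.

Extend such a pseudo-orbit backwards by the true past of its starting point. This past misses the same ball for at least $L^2/2$ steps. By shadowing, an endpoint in the box lies within $O(R_m\ell)$ of the unstable manifold of a past which avoids the spot. Its coordinate $v$ then belongs to $Y$.
\end{proof}

\subsection{The descent}
Assume $(S_{j+1})$, and suppose that $(S_j)$ fails for some parameters and some $l$. Write $W=W_{T_j,l}$. There is a space $E$ of dimension $k\ge h^{-D+\eta_j}$ on which $\|P_jWf\|\ge a_j\|f\|$. Below, $U$, $\F$, $\mathsf T_t$ and the other local objects stand for their direct sums over the centers.

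\para{Step 1: choice of a subspace and of a radius.}
In each box let
\[
\Xi_R=\bigcup_{(u_0,v_0)}\{(u,v):|u-u_0|\le R,\ |A^{-T}(v-v_0)|\le R\},\qquad R\le R_{j+1},
\]
where $(u_0,v_0)$ runs over the coordinates of the points $\rho_0\in Z_j$ in the box. For each such point let
\[
I(\rho_0)=\{-H^{-1}v(\f'):(\p',\f')\in Z_j'\cap B(\rho_0,\ell)\}\subset B(u_0,C).
\]
Use \eqref{eq:dense}, the bound $\mu\le C_\eps\mu^-\otimes\mu^+$, and the first half of \eqref{eq:G1} at $\rho_0$. They give
\begin{equation}\label{eq:I}
\nu(I(\rho_0))\gap1 .
\end{equation}
The total mass of $\nu$ is $\lap\Gamma^D$, so the $u_0$ are covered by $\lap\Gamma^D$ unit balls. By \eqref{eq:G2}, the sets $\Xi_{R_{j+1}}\cap\{v\in Y\setminus Y^*\}$ of all the boxes are then covered by
\[
\lap(\Gamma\ell)^{-2D}\cdot\Gamma^D\cdot h^{2\eta_j}\Gamma^D=h^{-D+2\eta_j}
\]
balls of radius $\Lambda$. The restriction of $\F$ to one such ball is within $O(h^\infty)$ of an operator of rank $O(\Lambda^{2d})$. We remove $o(k)$ dimensions from $E$, and use Lemma \ref{lem:out}. We may then assume that, on $E$,
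\begin{equation}\label{eq:good}
\F UW\text{ is negligible on }\Xi_{R_{j+1}}\cap\{v\notin Y^*\}.
\end{equation}

Consider the quadratic forms $\mathfrak q_R(f)=\|\one_{\Xi_R}\F UWf\|^2$ on $E$, for $R=R_jL^{2i}$ and $1\le i\le\sqrt L$. They increase with $R$. They lie between $ca_j^2\|f\|^2$ and a fixed power of $1/h$ times $\|f\|^2$. For one of these radii, the ratio of the determinants of $\mathfrak q_{L^2R}$ and $\mathfrak q_R$ is therefore $e^{O(k\sqrt L)}$. Passing to a subspace, still denoted by $E$ and of dimension at least $k/3$, we get
\begin{equation}\label{eq:double}
\mathfrak q_{L^2R}\lap\mathfrak q_R\quad\text{on }E .
\end{equation}
We equip $E$ with the Hilbert norm $\mathfrak q_{L^2R}^{1/2}$.

\para{Step 2: test states.}
In each box let $\Omega$ be the set of pairs $(u,v')$ such that, for some $\rho_0$ as above, $u\in I(\rho_0)$ and $|v'-A^{-T}v_0|\le2R$. Give it the measure $(2\pi)^{-d}|\det A|\,d\nu(u)\,dv'$, and define
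\[
\Q:L^2(\R^d)\to L^2(\Omega),\qquad(\Q f)(u,v')=\langle f,\varphi^A_{u,v'}\rangle .
\]
If we integrate over all $v'$, Plancherel's formula gives
\begin{equation}\label{eq:upper}
\Q^*\Q\le\vartheta,\qquad\vartheta=\nu*\big(|\det A|\,g(A\,\cdot)^2\big).
\end{equation}
Here $\vartheta$ acts by multiplication, and $|\hat\vartheta|\le|\hat\nu|$.

Let $t_j$ be a centered Gaussian vector with covariance $R^2$. We claim that
\begin{equation}\label{eq:lower}
\E\ \mathsf T_t^*\Q^*\Q\mathsf T_t\gap\F^*\one_{\Xi_R}\F .
\end{equation}
Indeed, the average of the projector on $\mathsf T_t^*\varphi^A_{u,v'}$ has a Gaussian Wigner function. In position, its center is within $R$ of $u$ and its covariance is comparable to $R^2$. In momentum, its center is $A^Tv'$ and its covariance is $\frac12A^TA$. This average thus equals $(2\pi)^d\F^*p\F$, where $p$ is the Gaussian density with the same center and with covariance smaller by $\frac12\mathrm{Id}$.

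Take $(u_1,v_1)\in\Xi_R$, associated with $\rho_0$. The set $\Omega$ contains $I(\rho_0)\times B(A^{-T}v_1,1)$, and on this product $p(u_1,v_1)\ge cR^{-d}|\det A|^{-1}$. So \eqref{eq:lower} follows from \eqref{eq:I}.

\para{Step 3: a tilt for which the rank is large.}
Let $S_t=\Q\mathsf T_tUW|_E$. The event $|t_j|>LR$ has probability $O(h^\infty)$. By \eqref{eq:lower} and \eqref{eq:double}, we can fix $t_j$ with $|t_j|\le LR\le R_{j+1}L^{-2}$ such that
\[
\|S_t\|_2^2\gap\dim E .
\]
The translated test states have FBI transforms $O(h^\infty)$ outside $\Xi_{L^2R}$. Together with \eqref{eq:good}, this shows that, up to a negligible error,
\[
S_t=\big(\Q\mathsf T_t\F^*\one_{v\in Y^*}\big)\circ\big(\one_{\Xi_{L^2R}}\F UW|_E\big).
\]
The second factor is an isometry. Moreover $\F^*\one_{v\in Y^*}\F$ is the Fourier multiplier $w(-i\partial_u)$, which commutes with $\mathsf T_t$. By \eqref{eq:upper} and \eqref{eq:G2},
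\begin{align*}
\|S_t\|_4^4&\le1+2\sum_{\text{centers}}\tr\big(\vartheta\,w(-i\partial_u)\big)^2\\
&\le1+\sum_{\text{centers}}\iint w(v)w(v')|\hat\nu(v-v')|^2dv\,dv'\le h^{-D-C\eta_j}.
\end{align*}
Apply \eqref{eq:PZ} and return to the original norm of $E$. We obtain
\begin{equation}\label{eq:large}
\rk_{ha_j}(\Q\mathsf T_tUW)\ge h^{-D+C_7\eta_j},
\end{equation}
where $C_7$ depends only on $\Ob$.

\para{Step 4: the same rank is small.}
Keep this $t_j$ and this $\Q$, but let $\beta_j$ be real. Insert \eqref{eq:coh} in the definition of $W_{T_j,l}$, and use
\[
M^n(1-M)^{-1}=(1-M)^{-1}-\sum_{i<n}M^i .
\]
By the last assertion of Lemma \ref{lem:coh}, the finite sum produces integrals of $e^{-z^2-iTz}$ against polynomials, with $T\ge T_j-1\ge c\eps L$. They are negligible.

For $(u,v')\in\Omega$, the point $(Au,v')$ is within $O(R)$ of a point of $F^{n-1}Z_j'\subset F^{-1}Z_{j+1}$. So the coefficients of $e(z)$ factor through $P_{j+1}$, up to a negligible error. Hence
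\[
\Q\mathsf T_tUW_{T_j,l}=\sum_{l'}\mathcal C_{l'}\,P_{j+1}W_{T_{j+1},l+l'}+\text{negligible},
\]
with boundedly many terms. We have $\|\mathcal C_{l'}\|\le h^{-C_6+3}$, where $C_6$ depends only on $d$. Indeed, the number of centers, the measure of $\Omega$ and the norms of the coefficients of $e(z)$ are bounded by such powers of $1/h$.

By $(S_{j+1})$, the left side is within $O(h^3a_j)$ of an operator of rank $O(h^{-D+\eta_{j+1}})$, for every real $\beta_j$. The operator $\Q\mathsf T_tU$ does not depend on $\beta_j$, so Lemma \ref{lem:cont} lets us pass to $\beta_j=i\Lambda$. At this value $W_{T_j,l}$ depends negligibly on $t_j$, so it is negligibly close to $W$. Thus
\[
\rk_{ha_j}(\Q\mathsf T_tUW)\lap h^{-D+\eta_{j+1}} .
\]
This contradicts \eqref{eq:large} if $C_5\ge C_7+1$. We have proved that $(S_{j+1})$ implies $(S_j)$.

\subsection{End of the proof}
It remains to see that $(S_0)$ is false. All spots are now damped. Write $n=n_{-1}$, and consider for $\rho,\rho'\in Z_{-1}$ the entries
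\[
\int_{\im z=y_0,\ |\re z|\le L}e^{-z^2-iT_0z}\sum_{i\ge0}\langle M(z)^i\varphi_\rho,\varphi_{F^n\rho'}\rangle\,dz .
\]
The terms with $i>c_0L$ are negligible: move the contour to a large fixed $\im z$ and use $T_0=O(\eps L)$.

For $i\le c_0L$, the expansion of \S\ref{sec:coh} shows that $(M^i)^*\varphi_{F^n\rho'}$ is microlocalized within $h^{1/4}$ of $F^{n-i}\rho'$. Since $\rho'$ is free and has the same spot as $\rho$, only $i=n$ contributes. For $i=n$ the state has width $\lap\ell$. By the separation of $Z_{-1}$, only $\rho=\rho'$ contributes. The leading term of the expansion shows that the diagonal entries have modulus at least $e^{-Cn}\gap1$.

The states $\varphi_{F^n\rho'}$ are almost orthonormal and centered in $F^{-1}Z_0$. So this matrix is, up to a negligible error, a bounded operator times $P_0W_{T_0,0}$. By \eqref{eq:card},
\[
\rk_h(P_0W_{T_0,0})\gap h^{-D}.
\]
Since $a_0=h$ and $\eps$ is small compared with $\eta_0$, this contradicts $(S_0)$. Proposition \ref{prop:key}, and with it Theorem \ref{thm:main}, is proved. \qed

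\section{Proof of the fractal Weyl lower bound for generic obstacles}\label{sec:baire}

\begin{proof}[Proof of Theorem \ref{thm:new}]
The space $\mathfrak O$ is covered by countably many open sets $\mathcal V$ as in Theorem \ref{thm:main}. It is enough to work in one of them. Put $\gamma_0=\gamma(\mathcal V)+2$. For $k\ge1$, let $\mathcal G_k$ be the set of $\Ob'\in\mathcal V$ which have, for some $r>k$, more than $r^{D(\Ob')-3/k}$ resonances in the open box
\[
\{r<\re\lambda<r+1,\ \im\lambda>-\gamma_0\}.
\]
Resonances depend continuously on the obstacles, and $D$ is upper semicontinuous. So $\mathcal G_k$ is open.

It is also dense. By Lemma \ref{lem:gp}, any nonempty open subset of $\mathcal V$ contains some $\Ob$ in general position, together with a neighborhood $\mathcal U$ of $\Ob$ on which $D\le D(\Ob)+1/k$. Apply Theorem \ref{thm:main} with $\eta=1/k$ and $r$ large. The region in that theorem is covered by $O(\log r)$ open boxes. One of them shows that $\mathcal U$ meets $\mathcal G_k$.

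On the residual set $\bigcap_k\mathcal G_k$ we have, for $\gamma\ge\gamma_0$,
\[
D\le\limsup_{r\to+\infty}\frac{\log N(r,\gamma)}{\log r}\le d_B\le D .
\]
The second inequality is Theorem \ref{thm:old} and the third is Lemma \ref{lem:cover}. All three quantities are therefore equal.
\end{proof}

\begin{thebibliography}{EMW10}
\bibitem[ACW21]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).
\bibitem[BR75]{BR} R. Bowen, D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[CFH08]{CFH} Y. Cao, D.-J. Feng, W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008).
\bibitem[CP22]{CP} Y. Chaubet, V. Petkov, \emph{Dynamical zeta functions for billiards}, arXiv:2201.00683.
\bibitem[Chr05]{Ch} T. Christiansen, \emph{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. 259 (2005).
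\bibitem[CR12]{CR} M. Combescure, D. Robert, \emph{Coherent states and applications in mathematical physics}, Springer, 2012.
\bibitem[Cun26]{Cu} T. Cunningham, \emph{Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps}, arXiv:2602.20392.
\bibitem[DZ16]{DZ} S. Dyatlov, J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem[EMW10]{EMW} A. Ebersp\"acher, J. Main, G. Wunner, \emph{Fractal Weyl law for three-dimensional chaotic hard-sphere scattering systems}, Phys. Rev. E 82 (2010).
\bibitem[Fal88]{Fa} K. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988).
\bibitem[FS21]{FS} D.-J. Feng, K. Simon, \emph{Dimension estimates for $C^1$ iterated function systems and repellers. Part II}, arXiv:2106.14393.
\bibitem[G\'er88]{Ge} C. G\'erard, \emph{Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes}, M\'em. Soc. Math. France 31 (1988).
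\bibitem[GZ99]{GZ} L. Guillop\'e, M. Zworski, \emph{The wave trace for Riemann surfaces}, Geom. Funct. Anal. 9 (1999).
\bibitem[Hag06]{Ha} M. Hager, \emph{Instabilit\'e spectrale semiclassique d'op\'erateurs non-autoadjoints II}, Ann. Henri Poincar\'e 7 (2006).
\bibitem[Ika88]{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).
\bibitem[JN12]{JN} D. Jakobson, F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. 22 (2012).
\bibitem[JT23]{JT} L. Jin, Z. Tao, \emph{Counting Pollicott--Ruelle resonances for Axiom A flows}, arXiv:2306.02297.
\bibitem[JPS07]{JPS} T. Jordan, M. Pollicott, K. Simon, \emph{Hausdorff dimension for randomly perturbed self affine attractors}, Comm. Math. Phys. 270 (2007).
\bibitem[KH95]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.
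\bibitem[LSZ03]{LSZ} W. Lu, S. Sridhar, M. Zworski, \emph{Fractal Weyl laws for chaotic open systems}, Phys. Rev. Lett. 91 (2003).
\bibitem[NSZ14]{NSZ} S. Nonnenmacher, J. Sj\"ostrand, M. Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. 179 (2014).
\bibitem[NZ07]{NZ} S. Nonnenmacher, M. Zworski, \emph{Distribution of resonances for open quantum maps}, Comm. Math. Phys. 269 (2007).
\bibitem[Pet02]{Pe} V. Petkov, \emph{Lower bounds on the number of scattering poles for several strictly convex obstacles}, Asymptot. Anal. 30 (2002).
\bibitem[PS17]{PS} V. Petkov, L. Stoyanov, \emph{Geometry of the generalized geodesic flow and inverse spectral problems}, Wiley, 2017.
\bibitem[Sch18]{Sc} E. Schenck, \emph{Resonances near the real axis for manifolds with hyperbolic trapped sets}, arXiv:1806.06745.
\bibitem[Sj\"o90]{Sj90} J. Sj\"ostrand, \emph{Geometric bounds on the density of resonances for semiclassical problems}, Duke Math. J. 60 (1990).
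\bibitem[Sj\"o11]{Sj14} J. Sj\"ostrand, \emph{Weyl law for semi-classical resonances with randomly perturbed potentials}, arXiv:1111.3549.
\bibitem[Soa26]{So} L. Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.
\bibitem[Vac23]{Va} L. Vacossin, \emph{Improved fractal Weyl upper bound in obstacle scattering}, arXiv:2301.11077.
\bibitem[Yom83]{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).
\bibitem[Zwo17]{Zw} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017).
\end{thebibliography}

\end{document}
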